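\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\etac}{\eta_{\mathrm{c}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\allowdisplaybreaks

\begin{document}

\title{A Formula for the Complete Contraction Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the best constant in the strong data processing inequality for
relative entropy in the presence of a quantum reference system, for every
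finite dimensional quantum channel. The constant is the value of an explicit
semidefinite program in the Choi matrix, and its distance from one is
multiplicative under tensor products. The proof combines a sharpened
Kadison--Schwarz inequality with a matching family of states. It follows that
depolarizing noise of rate $1-\Theta(1/\sqrt{k})$ destroys information in deep
circuits of fan-in $k$, even when the gates are arbitrary channels.
We also show that an entirely classical wiretap channel of zero secrecy capacity
can be superactivated, and we determine exactly when this happens if the
eavesdropper has an erasure channel.
\end{abstract}

\section{Introduction}

The data processing inequality says that noise cannot increase information. Its
strong form says how much must be lost. For a classical channel $W$ with input
$X$ and output $B$, the \emph{contraction coefficient} $\eta(W)$ is the least
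number such that $I(U;B)\le \eta(W)\, I(U;X)$ for all Markov chains $U\to X\to B$.
It is known exactly.

\begin{theorem}[\cite{OP}]\label{thm:classical}
For every channel $W$ with finite alphabets,
\begin{equation}\label{eqn:pairs}
\eta(W)=1-\inf_{\lambda}\ \sum_b \Bigg(\sum_{x:\,\lambda_x>0} \frac{\lambda_x}{W(b|x)}\Bigg)^{-1},
\end{equation}
where $\lambda$ ranges over probability distributions supported on two input
letters, and $1/0=\infty$, $1/\infty=0$.
\end{theorem}

One reason this coefficient is so useful is that the inequality survives conditioning. If
$R$ is any other random variable present before the noise acts, then by fixing
its value and averaging we get
\begin{equation}\label{eqn:cond}
I(U;B|R)\le \eta(W)\, I(U;X|R).
\end{equation}
This allows a network to be analyzed one noisy link at a time, with $R$ standing
for the rest of the network. The limits on noisy circuits due to Evans and
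Schulman \cite{ES} and the percolation bounds of Polyanskiy and Wu \cite{PW} are
obtained in this way.

A quantum system $R$ has no value to fix, so the conditional inequality needs its
own constant. The \emph{complete contraction coefficient} $\etac(\N)$ of a
quantum channel $\N$ from $A$ to $B$ is the least $\eta\in[0,1]$ such that
\begin{equation}\label{eqn:def}
D\big(\N(\rho)\,\|\,\N(\sigma)\big)\le \eta\, D(\rho\|\sigma)+(1-\eta)\, D(\rho_R\|\sigma_R)
\end{equation}
for all systems $R$ and all states $\rho,\sigma$ on $AR$ with
$D(\rho\|\sigma)<\infty$, where $\N$ acts only on $A$. Contraction with a
reference system, and its relation to the less noisy order, was studied by Hirche,
Rouz\'e and Stilck Fran\c{c}a \cite{HRF}, and recently by Hirche, George, Nuradha
and Wilde \cite{HGNW}, who apply it to quantum networks. The definition involves
references of unbounded dimension, so it is not even evident that $\etac$ can be
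computed. The standard substitute is the Doeblin bound \cite{Hir24,GHNW}: if $\N$
replaces its input by a fixed state with probability $\alpha$, then
$\etac(\N)\le 1-\alpha$. As far as we know, the exact value of $\etac$ has been
open, even for the depolarizing channel and for general classical channels.

In this paper we compute it for all channels, and use the answer to study
private communication.

\subsection{The Complete Contraction Coefficient}

Let $J=\sum_{i,j}\ket{i}\bra{j}\otimes\N(\ket{i}\bra{j})$ be the Choi matrix of
$\N$, and consider the semidefinite program
\begin{equation}\label{eqn:sdp}
\kappa(\N):=\max\left\{\,2\tr Q-\|\tr_B Z\|\ :\
\begin{bmatrix} J & I_A\otimes Q\\ I_A\otimes Q & Z\end{bmatrix}\succeq 0\right\}
\end{equation}
over Hermitian matrices $Q$ on $B$ and $Z$ on $AB$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\N$ be a quantum channel with input dimension $d_A\ge2$. Then
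$$\etac(\N)=1-\kappa(\N).$$
Moreover:
\begin{enumerate}
\item If $J$ is invertible, then
\begin{equation}\label{eqn:dual}
\kappa(\N)=\min_{\lambda}\ \tr\Big[\big(\tr_A[(\lambda\otimes I_B)J^{-1}]\big)^{-1}\Big],
\end{equation}
where $\lambda$ ranges over states on $A$.
\item The same number is given by
$$\etac(\N)=\sup_{\rho_R=\sigma_R}\frac{D(\N(\rho)\|\N(\sigma))}{D(\rho\|\sigma)}
=\sup_{\rho_{UAR}}\frac{I(U;B|R)}{I(U;A|R)},$$
where the denominators are required to be positive and finite. The suprema do not change
if $R$ has dimension $d_A^2$ and $U$ is a classical bit.
\item For any other channel $\M$ we have
$1-\etac(\N\otimes\M)=(1-\etac(\N))(1-\etac(\M))$.
\end{enumerate}
\end{theorem}

For example, the depolarizing channel $\mathcal{D}_p(\rho)=(1-p)\rho+pI/d$ with
$0<p\le1$ has
\begin{equation}\label{eqn:depol}
\etac(\mathcal{D}_p)=\frac{(d^2-1)(1-p)^2}{1+(d^2-2)(1-p)}
\end{equation}
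(see Lemma \ref{lem:depol}), whereas the Doeblin bound is $1-p$. The quadratic
behavior near $p=1$ has a consequence for fault tolerance. By a \emph{$p$-noisy circuit
of fan-in $k$} we mean an acyclic circuit in which each gate is an arbitrary
channel from at most $k$ qubits to any number of qubits, and each wire passes
once through the qubit channel $\mathcal{D}_p$. In particular, gates may measure, reset, and
supply fresh qubits.

\begin{theorem}\label{thm:circuit}
Let $k\ge2$ and
$$1-\frac{1}{\sqrt{3k+1}-1}<p<1,\qquad\text{so that}\qquad \gamma:=\frac{3k(1-p)^2}{3-2p}<1.$$
Suppose the input $A$ of a $p$-noisy circuit of fan-in $k$ is in an arbitrary joint
state with a system $U$. If $S$ is a set of output wires and every path from an
input wire to $S$ contains at least $\ell$ gates, then
$$I(U;S)\le |S|\,\gamma^{\ell}\, I(U;A).$$
\end{theorem}

For arbitrary gates, Razborov \cite{Raz} proved loss of information when
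$p>1-1/k$. Kempe, Regev, Unger and de Wolf \cite{KRUW} reached
$1-\Theta(1/\sqrt{k})$ under the assumption that the multi-qubit gates are unitary.
Theorem \ref{thm:circuit} reaches this order without that assumption. For $k=2$
it applies when $p\ge0.393$, compared with $0.5$ in \cite{Raz} and $0.357$ in
the restricted model of \cite{KRUW}. The order $1/\sqrt{k}$ is optimal, since
classical majority gates can preserve information about a bit to any depth once
$1-p\ge C/\sqrt{k}$ \cite{MMP}.

\subsubsection*{Techniques}

A well-known proof of the data processing inequality \cite{PuW,Kos,Petz} writes the
relative entropy as an integral of quadratic maximization problems over a test
matrix $h$. A test on the output is pulled back to the test $\N^*(h)$ on the input.
This preserves the linear term, and the Kadison--Schwarz inequality
\begin{equation}\label{eqn:ks}
\N^*(h)^*\N^*(h)\preceq\N^*(h^*h)
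\end{equation}
shows that the quadratic cost does not go up. To prove \eqref{eqn:def} we must
instead split $h$ into two tests, one on $AR$ and one on $R$ alone, whose
\emph{average} cost does not go up. The Doeblin bound does this by finding a
constant channel inside $\N$ as a summand. We observe that it is enough to find a
constant map as an \emph{off-diagonal block} of a larger completely positive map
that has $\N$ in its corner. This is the constraint in \eqref{eqn:sdp}, and it leads to
a sharpening of \eqref{eqn:ks}, proved in Section \ref{sec:schwarz}.

For the lower bound we encode a bit in the sign of a branch of weight $t$ in a
pure state. As $t\to0$, the information about the bit is dominated by terms of order
$t\log(1/t)$, whose coefficients depend only on the supports of certain states.
Such logarithmic singularities were used by Siddhu \cite{Sid} to study quantum
capacity. For our states, the fraction of information lost is the squared length of a
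projected vector, and this vector turns out to define an off-diagonal block of
the same kind as before. So the two bounds meet. Expressions resembling
\eqref{eqn:sdp} also arise for the geometric R\'enyi divergence between channels
\cite{FF}. The proof of Theorem \ref{thm:main} is in Section \ref{sec:main}, and
Theorem \ref{thm:circuit} is deduced in Section \ref{sec:circuit}.

\subsection{Superactivation of Classical Wiretap Channels}

For a classical channel, Theorem \ref{thm:main} takes a form very close to
Theorem \ref{thm:classical}.

\begin{corollary}\label{cor:classical}
If $W$ is classical, then $\etac(W)$ is given by the right hand side of
\eqref{eqn:pairs}, with $\lambda$ ranging over all distributions of full support.
In particular, $\etac(W)=1$ if and only if every output letter has probability
zero under some input letter.
\end{corollary}

Beigi and Gohari \cite{BG} showed that conditioning on a quantum system can do
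things that conditioning on a random variable cannot. For contraction coefficients the gap
is as large as possible. Consider the \emph{exclusion channel} on $n\ge3$
letters, which outputs a uniformly random letter different from its input. It has
\begin{equation}\label{eqn:exclusion}
\eta(W)=\frac{1}{n-1}\qquad\text{and}\qquad\etac(W)=1.
\end{equation}

This gap has an operational meaning. A \emph{wiretap channel} has one output for
a receiver, Bob, and one for an eavesdropper, Eve. Its private capacity $P$ is
the best rate of secret communication to Bob. Zhu and Wang \cite{ZW} recently
showed that two quantum channels with $P=0$ can together have $P>0$; further
examples appear in \cite{UHE,Sep}. Hirche \cite{Hir26} related this
phenomenon to the failure of the complete less noisy order. For two classical wiretap
channels it cannot occur, and it is natural to ask whether both channels must be
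quantum. We show that one of them can be entirely classical.

Let $W_e$ be the classical wiretap channel in which Bob receives the output of
$W$, while Eve independently receives the input letter with probability $e$ and an
erasure symbol otherwise. By the theorem of Csisz\'ar and K\"orner \cite{CK},
$P(W_e)=\max\,[I(U;B)-e\,I(U;X)]$, which vanishes exactly when $e\ge\eta(W)$. Let
$\mathcal{E}$ be the erasure channel that hands its quantum input to Bob or to Eve
with probability $1/2$ each. By symmetry $P(\mathcal{E})=0$.

\begin{theorem}\label{thm:wiretap}
Let $W$ be a classical channel with $n\ge2$ input letters, and let $e\in[0,1]$.
\begin{enumerate}
\item If $e<\etac(W)$, then $P(W_e\otimes\mathcal{E})>0$, where $\mathcal{E}$ has
input dimension $n^2$.
\item If $e\ge\etac(W)$, then $P(W_e\otimes\mathcal{H})=P(\mathcal{H})$ for every
quantum wiretap channel $\mathcal{H}$.
\end{enumerate}
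Thus $W_e$ has zero private capacity and can be superactivated if and only if
$\eta(W)\le e<\etac(W)$.
\end{theorem}

For instance, suppose that one of three letters is sent, that Bob is only told one
of the two letters that were not sent, and that Eve reads the letter with
probability $0.99$. By \eqref{eqn:exclusion} this channel has no secrecy capacity,
yet together with $\mathcal{E}$ it carries private information at a positive rate.
Theorem \ref{thm:wiretap} is proved in Section \ref{sec:wiretap}.

\section{Preliminaries}

All systems are finite dimensional, $d_A$ is the dimension of $A$, and logarithms
are natural. We write $X^*$ for the conjugate transpose, $\|X\|$ for the spectral
norm, and $\preceq$ for the semidefinite order. Inner products are conjugate
linear in the first argument. Identity tensor factors are often omitted.

\subsection{Linear Algebra}

\noindent{\bf Choi Matrices.} The Choi matrix of a linear map $\Phi$ on matrices
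on $A$ is $\sum_{i,j}\ket{i}\bra{j}\otimes\Phi(\ket{i}\bra{j})$. By Choi's theorem
\cite{Choi}, it is positive semidefinite if and only if
$\Phi(X)=\sum_a K_aXK_a^*$ for some matrices $K_a$. A channel $\N$ is such a map
that preserves the trace. In that case $V=\sum_aK_a\otimes\ket{a}$ is an isometry
from $A$ to $BE$, called a dilation of $\N$, and the adjoint map is
$\N^*(h)=V^*hV$. A classical channel $W$ measures its input, and has Choi matrix
$\sum_{x,b}W(b|x)\ket{x}\bra{x}\otimes\ket{b}\bra{b}$.

We will pass between block matrices and pairs of linear maps as follows.

\begin{lemma}\label{lem:block}
Let $\N$ have Choi matrix $J$, and let $Q$ be any matrix on $B$. Consider the
conditions
\begin{equation}\label{eqn:block}
\begin{bmatrix} J & I_A\otimes Q\\ I_A\otimes Q^* & Z\end{bmatrix}\succeq 0
\end{equation}
and
\begin{equation}\label{eqn:pair}
T^*hV=\tr[Qh]\,I_A\ \text{ for all $h$ on $B$},\qquad T^*T=(\tr_BZ)^\top.
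\end{equation}
If $Z$ satisfies \eqref{eqn:block}, then some dilation $V$ of $\N$ and some
$T:A\to BE$ satisfy \eqref{eqn:pair}. Conversely, if a dilation $V$ and a map $T$
satisfy the first identity in \eqref{eqn:pair}, then some $Z$ satisfies
\eqref{eqn:block} and the second identity.
\end{lemma}

\begin{proof}
Up to the order of the tensor factors, the matrix in \eqref{eqn:block} is the
Choi matrix of
$$X\mapsto\begin{bmatrix}\N(X)&\tr[X]\,Q\\ \tr[X]\,Q^*&\Phi(X)\end{bmatrix},$$
where $\Phi$ has Choi matrix $Z$. By Choi's theorem it is positive semidefinite
exactly when there are $K_a,T_a:A\to B$ such that, for all $X$,
$$\sum_aK_aXK_a^*=\N(X),\qquad \sum_aK_aXT_a^*=\tr[X]\,Q,\qquad\sum_aT_aXT_a^*=\Phi(X).$$
Put $V=\sum_aK_a\otimes\ket{a}$ and $T=\sum_aT_a\otimes\ket{a}$. Pairing the middle
identity with $h$ shows that it is equivalent to $T^*hV=\tr[Qh]I_A$ for all $h$. The last
identity gives $(\tr_BZ)_{ij}=\tr\Phi(\ket{i}\bra{j})=\bra{j}T^*T\ket{i}$. For the
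converse, use the last identity to define $\Phi$, and hence $Z$.
\end{proof}

\subsection{Information Theory}

\noindent{\bf Entropy.} We write $H(\rho)=-\tr[\rho\log\rho]$ and
$D(\rho\|\sigma)=\tr[\rho(\log\rho-\log\sigma)]$, and $H_2$ for the binary entropy.
As usual, $I(U;A)=D(\rho_{UA}\|\rho_U\otimes\rho_A)$ and $I(U;A|R)=I(U;AR)-I(U;R)$.
We use three standard facts: $D$ does not increase under channels, the two
marginals of a bipartite pure state have equal entropy, and
\begin{equation}\label{eqn:gibbs}
H(\rho)\le-\tr[\rho\log\tau]\qquad\text{whenever $\tau\succ0$ and $\tr\tau\le1$.}
\end{equation}
Applying \eqref{eqn:def} with reference $UR$ and $\sigma=\rho_U\otimes\rho_{AR}$
gives, for every state $\rho_{UAR}$,
\begin{equation}\label{eqn:mi}
I(U;BR)\le\eta\, I(U;AR)+(1-\eta)\,I(U;R)\qquad\text{for all }\eta\in[\etac(\N),1].
\end{equation}

\noindent{\bf A Variational Formula.} For states $\rho,\sigma$, a matrix $h$, and
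$s\in(0,1)$, let
$$G_s(\rho,\sigma;h):=2\re\tr[h^*(\rho-\sigma)]-s\tr[\rho\, h^*h]-(1-s)\tr[\sigma\, hh^*].$$
The following is a form of the formulas of \cite{PuW,Kos,LR}. A proof is
included in the appendix.

\begin{lemma}\label{lem:var}
For all states $\rho,\sigma$,
$$D(\rho\|\sigma)=\int_0^1(1-s)\,\sup_h G_s(\rho,\sigma;h)\,\mathrm{d}s.$$
\end{lemma}

\noindent{\bf Private Capacity.} For a wiretap channel $\mathcal{H}$ with outputs
$B$ for Bob and $Y$ for Eve, let $P_1(\mathcal{H})$ be the supremum of
$I(U;B)-I(U;Y)$ over all ensembles of input states indexed by a classical variable
$U$. The coding theorem of \cite{Dev,CWY} states that
\begin{equation}\label{eqn:private}
P(\mathcal{H})=\sup_{m\ge1}\frac1m P_1(\mathcal{H}^{\otimes m}).
\end{equation}

\section{A Sharpened Schwarz Inequality}\label{sec:schwarz}

In this section we split a test on $BR$ into a test on $R$ and a test on $AR$. The
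first is obtained by averaging over $B$ against the optimal $Q$ in
\eqref{eqn:sdp}. The point is that on what remains, \eqref{eqn:ks} improves by the
factor $1-\kappa(\N)$.

\begin{theorem}\label{thm:schwarz}
Suppose $\kappa(\N)>0$, and let $\eta\in(0,1]$ satisfy $\eta\ge1-\kappa(\N)$. For
every matrix $h$ on $BR$ there are matrices $h_0$ on $R$ and $h_1$ on $AR$ such that
\begin{align}
\eta\, h_1+(1-\eta)\,h_0&=\N^*(h),\label{eqn:s1}\\
\eta\, h_1^*h_1+(1-\eta)\,h_0^*h_0&\preceq\N^*(h^*h),\label{eqn:s2}\\
\eta\, h_1h_1^*+(1-\eta)\,h_0h_0^*&\preceq\N^*(hh^*).\label{eqn:s3}
\end{align}
\end{theorem}

\begin{proof}
Let $(Q,Z)$ be optimal in \eqref{eqn:sdp}; the maximum is attained by Lemma
\ref{lem:usc}. Since $\kappa(\N)>0$, we have $\tr Q>0$. Take $V$ and $T$ from Lemma
\ref{lem:block}. Setting $h=I$ in \eqref{eqn:pair} gives $T^*V=(\tr Q)I$, so
\begin{equation}\label{eqn:close}
(V-T)^*(V-T)=(1-2\tr Q)I+T^*T\preceq(1-\kappa(\N))I\preceq\eta I.
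\end{equation}
Given $h$ on $BR$, define
$$h_0:=\frac{\tr_B[Qh]}{\tr Q},\qquad g:=h-I_B\otimes h_0,\qquad
h_1:=I_A\otimes h_0+\frac{1}{\eta}\,\N^*(g).$$
Then \eqref{eqn:s1} holds because $\N^*(h)=h_0+\N^*(g)$.

By linearity, \eqref{eqn:pair} gives $T^*gV=I_A\otimes\tr_B[Qg]=0$. Hence
$\N^*(g)=(V-T)^*gV$, and
\begin{equation}\label{eqn:centered}
\N^*(g)^*\N^*(g)=V^*g^*(V-T)(V-T)^*gV\preceq\eta\, V^*g^*gV=\eta\,\N^*(g^*g),
\end{equation}
where the inequality uses $\|V-T\|^2\le\eta$ from \eqref{eqn:close}. Therefore
\begin{align*}
\eta\, h_1^*h_1+(1-\eta)\,h_0^*h_0
&=h_0^*h_0+h_0^*\N^*(g)+\N^*(g)^*h_0+\frac1\eta\,\N^*(g)^*\N^*(g)\\
&\preceq h_0^*h_0+h_0^*\N^*(g)+\N^*(g)^*h_0+\N^*(g^*g)\\
&=\N^*(h^*h),
\end{align*}
where the second step is \eqref{eqn:centered}, and the third holds because $\N^*$ is
unital and commutes with multiplication by matrices on $R$. This proves \eqref{eqn:s2}.

Since $Q$ is Hermitian, the same construction applied to $h^*$ produces $h_0^*$ and
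$h_1^*$. So \eqref{eqn:s3} is \eqref{eqn:s2} for $h^*$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Call a state on $UAR$ a \emph{hidden bit} if $U$ is a uniform classical bit,
$\dim R=d_A^2$, and $I(U;A)=I(U;R)=0$. Let $\eta_*(\N)$ be the least nonnegative
number such that
$$I(U;BR)\le\eta_*(\N)\,I(U;AR)\qquad\text{for all hidden bits.}$$
We will show that
\begin{equation}\label{eqn:chain}
1-\kappa(\N)\le\eta_*(\N)\le\etac(\N)\le1-\kappa(\N).
\end{equation}
The first inequality rests on the following lemma, which we prove at the end of
the section. When $J$ is invertible and $\lambda$ is a state on $A$, write
$$M_\lambda:=\tr_A[(\lambda\otimes I_B)J^{-1}].$$
This matrix is positive definite, since $M_\lambda\succeq I/\|J\|$.

\begin{lemma}\label{lem:lower}
If $J$ is invertible, then $\eta_*(\N)\ge1-\tr[M_\lambda^{-1}]$ for every state
$\lambda$ on $A$.
\end{lemma}

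\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the last inequality in \eqref{eqn:chain}, which is trivial if
$\kappa(\N)=0$. Otherwise let $\eta$ be as in Theorem \ref{thm:schwarz}. For states
$\rho,\sigma$ on $AR$ and any $h$ on $BR$,
\begin{align*}
G_s(\N(\rho),\N(\sigma);h)
&=2\re\tr[\N^*(h)^*(\rho-\sigma)]-s\tr[\rho\,\N^*(h^*h)]-(1-s)\tr[\sigma\,\N^*(hh^*)]\\
&\le\eta\, G_s(\rho,\sigma;h_1)+(1-\eta)\,G_s(\rho_R,\sigma_R;h_0),
\end{align*}
where we applied \eqref{eqn:s1}, \eqref{eqn:s2} and \eqref{eqn:s3} to the three
terms in turn. Taking suprema and integrating as in Lemma \ref{lem:var} gives
\eqref{eqn:def}. Hence $\etac(\N)\le1-\kappa(\N)$. The middle inequality in
\eqref{eqn:chain} follows from \eqref{eqn:mi}.

Next suppose that $J$ is invertible. By Schur complements, the constraint in
\eqref{eqn:sdp} says that $Z\succeq QJ^{-1}Q$. Thus
\begin{align*}
\kappa(\N)&=\max_Q\ \big(2\tr Q-\|\tr_B[QJ^{-1}Q]\|\big)\\
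&=\max_Q\min_\lambda\ \big(2\tr Q-\tr[QM_\lambda Q]\big)\\
&=\min_\lambda\max_Q\ \big(2\tr Q-\tr[QM_\lambda Q]\big)\\
&=\min_\lambda\ \tr[M_\lambda^{-1}].
\end{align*}
The third step is Sion's minimax theorem \cite{Sion}: the function is continuous,
concave in $Q$, and affine in $\lambda$, and the set of states is convex and compact. The last
step follows from
\begin{equation}\label{eqn:square}
2\re\tr Q-\tr[Q^*MQ]=\tr[M^{-1}]-\|M^{1/2}Q-M^{-1/2}\|_F^2,
\end{equation}
which holds for all $Q$ and all $M\succ0$, with $\|\cdot\|_F$ the Frobenius norm. This proves
part 1. Together with Lemma \ref{lem:lower}, it proves \eqref{eqn:chain} for
invertible $J$.

For general $\N$, let $\N_\eps=\mathcal{D}_\eps\circ\N$, whose Choi matrix
$(1-\eps)J+\eps I/d_B$ is invertible. By data processing,
$$\eta_*(\N)\ge\eta_*(\N_\eps)=1-\kappa(\N_\eps).$$
Lemma \ref{lem:usc} gives $\limsup_{\eps\to0}\kappa(\N_\eps)\le\kappa(\N)$, so
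\eqref{eqn:chain} holds for $\N$. The same display now shows that
$\kappa(\N_\eps)\ge\kappa(\N)$, and hence
\begin{equation}\label{eqn:limit}
\lim_{\eps\to0}\kappa(\N_\eps)=\kappa(\N).
\end{equation}

For part 2, both suprema are at most $\etac(\N)$, by \eqref{eqn:def} and
\eqref{eqn:mi}. The second is at least $\eta_*(\N)$, because $I(U;R)=0$ for a hidden bit.
For the first, let a hidden bit have conditional states $\rho_\pm$ on $AR$ with
average $\bar\rho$. These three states have the same marginal on $R$, and
$$I(U;AR)=\frac12\sum_\pm D(\rho_\pm\|\bar\rho),\qquad
I(U;BR)=\frac12\sum_\pm D(\N(\rho_\pm)\|\N(\bar\rho)).$$
So the first supremum is also at least $\eta_*(\N)$.

For part 3, let $\M$ map $A'$ to $B'$, and put $\kappa=\kappa(\N)$ and
$\kappa'=\kappa(\M)$. Fix two states on $AA'R$, and write $D_S$ for the relative entropy
between the resulting states on the systems $S$. Using \eqref{eqn:def} twice and then
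data processing,
\begin{align*}
D_{BB'R}&\le(1-\kappa)D_{AB'R}+\kappa D_{B'R}\\
&\le(1-\kappa)D_{AB'R}+\kappa(1-\kappa')D_{A'R}+\kappa\kappa'D_R\\
&\le(1-\kappa\kappa')D_{AA'R}+\kappa\kappa'D_R.
\end{align*}
Thus $\etac(\N\otimes\M)\le1-\kappa\kappa'$. In the other direction, data
processing and the choice of a product state $\lambda$ in \eqref{eqn:dual} give
$$\etac(\N\otimes\M)\ge\etac(\N_\eps\otimes\M_\eps)\ge1-\kappa(\N_\eps)\kappa(\M_\eps),$$
and we conclude by \eqref{eqn:limit}.
\end{proof}

It remains to construct the hidden bits.

\begin{proof}[Proof of Lemma \ref{lem:lower}]
By continuity we may assume that $\lambda$ is invertible. Let $F$ be a copy of $A$,
let $r=d_A^2$, and define the unit vector
$$\varphi:=\sum_i\ket{i}_A\otimes\sqrt{\lambda}\,\ket{i}_F.$$
Since $\lambda$ is invertible, for any system $C$ the map $X\mapsto(X\otimes I_F)\varphi$ is a
bijection from linear maps $A\to C$ to vectors in $CF$.

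Extend $\varphi$ to an orthonormal basis $\varphi,\varphi_1,\ldots,\varphi_{r-1}$ of $AF$.
For $t\in(0,1/2)$, consider the unit vectors in $AFR$ given by
$$\Psi_\pm:=\pm\sqrt{t}\ \varphi\otimes\ket{0}+\sqrt{\frac{1-t}{r-1}}\ \sum_{j=1}^{r-1}\varphi_j\otimes\ket{j}.$$
Let $U$ be a uniform sign, prepare $\Psi_U$, and discard $F$. The marginals of
$\Psi_\pm$ on $R$ and on $AF$ do not depend on the sign, so this is a hidden bit.

Fix a dilation $V:A\to BE$ of $\N$, and define two states on $EF$:
$$\omega:=\tr_B[V\varphi\varphi^*V^*],\qquad
\omega':=\frac{1}{r-1}\tr_B[V(I-\varphi\varphi^*)V^*].$$
Let $\Pi$ be the orthogonal projection onto the kernel of $\omega'$. None of these
depend on $t$. The first claim identifies $\tr[\Pi\omega]$ as a bound on the fraction
of information that is lost.

\begin{claim}\label{cla:entropy}
As $t\to0$,
\begin{align*}
I(U;AR)&\le t\log(1/t)+O(t),\\
I(U;BR)&\ge(1-\tr[\Pi\omega])\,t\log(1/t)-O(t).
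\end{align*}
\end{claim}

\begin{proof}
The pure state $V\Psi_\pm$ has marginal $\bar\omega:=t\omega+(1-t)\omega'$ on $EF$. So
for either value of $U$, the entropy of $BR$ is $H(\bar\omega)$. Averaging over $U$
removes the cross terms between the two summands of $\Psi_\pm$. These summands
occupy orthogonal subspaces of $R$, and after normalization their images under $V$ are pure
states with marginals $\omega$ and $\omega'$ on $EF$. Hence the average state of $BR$
has entropy $H_2(t)+tH(\omega)+(1-t)H(\omega')$, and
\begin{equation}\label{eqn:holevo}
I(U;BR)=H_2(t)-\big[H(\bar\omega)-tH(\omega)-(1-t)H(\omega')\big].
\end{equation}
This calculation is valid for any channel, and the bracket is nonnegative by concavity.
Applied to the identity channel, it gives $I(U;AR)\le H_2(t)=t\log(1/t)+O(t)$.

To bound the bracket from above, let $\tau=(1-t)\omega'+t\,\Pi/\dim(EF)$. This is
positive definite and has trace at most one, and its two terms have orthogonal
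supports. Therefore
\begin{align*}
H(\bar\omega)&\le-(1-t)\tr[\omega'\log\tau]-t\tr[\omega\log\tau]\\
&=(1-t)\big(H(\omega')-\log(1-t)\big)+t\big(\tr[\Pi\omega]\log(1/t)+O(1)\big),
\end{align*}
where the first step is \eqref{eqn:gibbs}. So the bracket in \eqref{eqn:holevo} is at
most $\tr[\Pi\omega]\,t\log(1/t)+O(t)$.
\end{proof}

\begin{claim}\label{cla:projection}
$\tr[\Pi\omega]\le\tr[M_\lambda^{-1}]$.
\end{claim}

\begin{proof}
Let $w=\Pi V\varphi$, a vector in $BEF$. Then
\begin{equation}\label{eqn:w}
\tr[\Pi\omega]=\|w\|^2=\langle w,V\varphi\rangle.
\end{equation}
Write $w=(T\otimes I_F)\varphi$ with $T:A\to BE$. Let $\xi\in AF$ be orthogonal to
$\varphi$. Since $\tr[\Pi\omega']=0$, we have $\Pi V\xi=0$. Every matrix $h$ on $B$
commutes with $\Pi$, so
$$\langle V^*h^*T\varphi,\xi\rangle=\langle w,hV\xi\rangle=\langle V\varphi,h\,\Pi V\xi\rangle=0.$$
Thus $(V^*h^*T\otimes I_F)\varphi$ is a multiple of $\varphi$, which forces $V^*h^*T$ to be
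a multiple of $I_A$. Taking adjoints and using linearity in $h$, there is a
matrix $Q$ on $B$ with $T^*hV=\tr[Qh]\,I_A$ for all $h$. In particular,
$\langle w,V\varphi\rangle=\langle\varphi,T^*V\varphi\rangle=\tr Q$.

Let $Z$ be given by Lemma \ref{lem:block}. Then $Z\succeq Q^*J^{-1}Q$ by
\eqref{eqn:block}, and so
$$\|w\|^2=\sum_{i,j}\bra{j}\lambda\ket{i}\,\bra{j}T^*T\ket{i}
=\tr[(\lambda\otimes I_B)Z]\ge\tr[Q^*M_\lambda Q].$$
Combining these facts,
$$\tr[\Pi\omega]=2\re\langle w,V\varphi\rangle-\|w\|^2
\le2\re\tr Q-\tr[Q^*M_\lambda Q]\le\tr[M_\lambda^{-1}],$$
where the first step is \eqref{eqn:w} and the last is \eqref{eqn:square}.
\end{proof}

Substitute the bounds of Claim \ref{cla:entropy} into
$I(U;BR)\le\eta_*(\N)I(U;AR)$, divide by $t\log(1/t)$, and let $t\to0$. This gives
$\eta_*(\N)\ge1-\tr[\Pi\omega]$, and Claim \ref{cla:projection} finishes the proof.
\end{proof}

\begin{remark}
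The Doeblin bound is one feasible point of \eqref{eqn:sdp}. If
$J\succeq\alpha\, I_A\otimes\tau$ for a state $\tau$, then $Q=\alpha\tau$ and
$Z=\alpha\, I_A\otimes\tau$ are feasible and have value $\alpha$.
\end{remark}

\section{Proof of Theorem \ref{thm:circuit}}\label{sec:circuit}

\begin{proof}
We follow the path counting argument of \cite{ES,PW}. By \eqref{eqn:depol}, the
noise on one wire has complete contraction coefficient
$\eta=3(1-p)^2/(3-2p)$, so $\gamma=k\eta$. With $y=1-p$, the condition $\gamma<1$ reads
$3ky^2-2y-1<0$, which holds for $0<y<1/(\sqrt{3k+1}-1)$.

Assign weights to wires as follows. An input wire has $c(w)=\eta$. An output wire
of a gate $g$ has $c(w)=\eta\, c(\mathrm{in}(g))$, where $\mathrm{in}(g)$ is the set of
wires entering $g$ and the weight of a set is the sum of its weights. By induction,
$c(w)\le\gamma^\ell$ if every path from an input wire to $w$ contains at least $\ell$
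gates.

Execute the gates in topological order, applying the noise to each wire as soon as
it is created. It suffices to show that at each stage, every set $S$ of wires
currently present satisfies
\begin{equation}\label{eqn:induct}
I(U;S)\le c(S)\,I(U;A).
\end{equation}
By part 3 of Theorem \ref{thm:main}, the noise on $m$ wires has coefficient
$\theta_m=1-(1-\eta)^m\le m\eta$. Before the first gate, \eqref{eqn:induct} is therefore
a case of \eqref{eqn:mi} with $R$ trivial.

Now execute a gate $g$. Write $S=S_0\cup S_1$, where $S_1$ consists of the $m$ wires of
$S$ that leave $g$. Then
\begin{align*}
I(U;S)&\le\theta_m\, I(U;S_0\cup\mathrm{in}(g))+(1-\theta_m)\,I(U;S_0)\\
&\le\big(c(S_0)+\theta_m\,c(\mathrm{in}(g))\big)\,I(U;A)\\
&\le c(S)\,I(U;A).
\end{align*}
The first step is \eqref{eqn:mi} with $R=S_0$, followed by data processing through
$g$. The second is the induction hypothesis, and the third uses $\theta_m\le m\eta$.
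\end{proof}

\section{Proof of Theorem \ref{thm:wiretap}}\label{sec:wiretap}

\begin{proof}
Let $X$ be the letter obtained by measuring the input of $W_e$, and let $B$ and $Y$
be the outputs of Bob and Eve. Since the erasures are independent of the input, for
any $U$ and $R$ we have
\begin{equation}\label{eqn:eve}
I(U;YR)=e\,I(U;XR)+(1-e)\,I(U;R).
\end{equation}

Suppose $e<\etac(W)$. By \eqref{eqn:chain} there is a hidden bit with
$I(U;BR)>e\,I(U;AR)$. As in \cite{ZW,Hir26}, we send $A$ through the main channel
and $R$ through $\mathcal{E}$. Since $U$ is independent of $A$, a party who does not
receive $R$ learns nothing about $U$. Thus
$$P(W_e\otimes\mathcal{E})\ge\frac12I(U;BR)-\frac12I(U;YR)
\ge\frac12\big(I(U;BR)-e\,I(U;AR)\big)>0,$$
where the first step is \eqref{eqn:private}, and the second uses \eqref{eqn:eve},
$I(U;R)=0$, and data processing from $A$ to $X$.

Suppose instead that $e\ge\etac(W)$. Comparing \eqref{eqn:mi}, applied to the measured
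input, with \eqref{eqn:eve} gives $I(U;BR)\le I(U;YR)$ for all $U$ and $R$. Consider
any ensemble of inputs to $m$ uses of $W_e\otimes\mathcal{H}$, and let $B'$ and $Y'$ be
the outputs of $\mathcal{H}^{\otimes m}$. Replacing $B_i$ by $Y_i$ one index at a time,
with the other outputs as the reference, yields $I(U;B^mB')\le I(U;Y^mB')$. Hence
$$I(U;B^mB')-I(U;Y^mY')\le I(U;B'|Y^m)-I(U;Y'|Y^m)\le P_1(\mathcal{H}^{\otimes m}).$$
The last step holds because $Y^m$ is classical, and fixing its value leaves an
ensemble of inputs to $\mathcal{H}^{\otimes m}$. By \eqref{eqn:private},
$P(W_e\otimes\mathcal{H})\le P(\mathcal{H})$. The reverse inequality follows by sending a
fixed letter through $W_e$.
\end{proof}

\begin{remark}
The second channel can also be taken to have a classical input. On input $(u,x)$,
let it give Bob and Eve one copy each of the state of $R$ conditioned on $U=u$ and
$X=x$. Its private capacity is zero by symmetry, and the argument above gives the
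rate $I(U;BR)-I(U;YR)>0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BG} S. Beigi and A. Gohari. On dimension bounds for auxiliary quantum
systems. \emph{IEEE Trans. Inform. Theory} 60, 2014.

\bibitem{CWY} N. Cai, A. Winter, and R. W. Yeung. Quantum privacy and quantum
wiretap channels. \emph{Probl. Inf. Transm.} 40, 2004.

\bibitem{Choi} M.-D. Choi. Completely positive linear maps on complex matrices.
\emph{Linear Algebra Appl.} 10, 1975.

\bibitem{CK} I. Csisz\'ar and J. K\"orner. Broadcast channels with confidential
messages. \emph{IEEE Trans. Inform. Theory} 24, 1978.

\bibitem{Dev} I. Devetak. The private classical capacity and quantum capacity of a
quantum channel. \emph{IEEE Trans. Inform. Theory} 51, 2005.

\bibitem{ES} W. S. Evans and L. J. Schulman. Signal propagation and noisy circuits.
\emph{IEEE Trans. Inform. Theory} 45, 1999.

\bibitem{FF} K. Fang and H. Fawzi. Geometric R\'enyi divergence and its applications
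in quantum channel capacities. \emph{Comm. Math. Phys.} 384, 2021.

\bibitem{GHNW} I. George, C. Hirche, T. Nuradha, and M. M. Wilde. Quantum Doeblin
coefficients: interpretations and applications. Preprint, 2025.

\bibitem{Hir24} C. Hirche. Quantum Doeblin coefficients: a simple upper bound on
contraction coefficients. Preprint, 2024.

\bibitem{Hir26} C. Hirche. Quantum estimation, channel orders, and private capacity.
arXiv:2610.03706, 2026.

\bibitem{HGNW} C. Hirche, I. George, T. Nuradha, and M. M. Wilde. Conditional
contraction coefficients and their applications to quantum networks.
arXiv:2608.27171, 2026.

\bibitem{HRF} C. Hirche, C. Rouz\'e, and D. Stilck Fran\c{c}a. On contraction
coefficients, partial orders and approximation of capacities for quantum channels.
\emph{Quantum} 6, 2022.

\bibitem{KRUW} J. Kempe, O. Regev, F. Unger, and R. de Wolf. Upper bounds on the
noise threshold for fault-tolerant quantum computing. \emph{Quantum Inf. Comput.}
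10, 2010.

\bibitem{Kos} H. Kosaki. Relative entropy of states: a variational expression.
\emph{J. Operator Theory} 16, 1986.

\bibitem{LR} A. Lesniewski and M. B. Ruskai. Monotone Riemannian metrics and
relative entropy on noncommutative probability spaces. \emph{J. Math. Phys.} 40, 1999.

\bibitem{MMP} A. Makur, E. Mossel, and Y. Polyanskiy. Broadcasting on random directed
acyclic graphs. \emph{IEEE Trans. Inform. Theory} 66, 2020.

\bibitem{OP} O. Ordentlich and Y. Polyanskiy. Strong data processing constant is
achieved by binary inputs. \emph{IEEE Trans. Inform. Theory} 68, 2022.

\bibitem{Petz} D. Petz. Quasi-entropies for finite quantum systems.
\emph{Rep. Math. Phys.} 23, 1986.

\bibitem{PW} Y. Polyanskiy and Y. Wu. Strong data-processing inequalities for
channels and Bayesian networks. In \emph{Convexity and Concentration}, Springer, 2017.

\bibitem{Sep} Private-capacity superactivation with fully separable discordant
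inputs. arXiv:2612.15078, 2026.

\bibitem{PuW} W. Pusz and S. L. Woronowicz. Form convex functions and the WYDL and
other inequalities. \emph{Lett. Math. Phys.} 2, 1978.

\bibitem{Raz} A. A. Razborov. An upper bound on the threshold quantum decoherence
rate. \emph{Quantum Inf. Comput.} 4, 2004.

\bibitem{Sid} V. Siddhu. Entropic singularities give rise to quantum transmission.
\emph{Nature Communications} 12, 2021.

\bibitem{Sion} M. Sion. On general minimax theorems. \emph{Pacific J. Math.} 8, 1958.

\bibitem{UHE} Uthirakalyani G, P. Halder, and D. Elkouss. Private communication from
Pauli channels with no privacy. arXiv:2609.20133, 2026.

\bibitem{ZW} C. Zhu and X. Wang. Private communication via zero-private-capacity
quantum channels. arXiv:2609.10520, 2026.

\end{thebibliography}

\appendix

\section{Elementary Calculations}

\begin{proof}[Proof of Lemma \ref{lem:var}]
Write $\rho=\sum_ia_iu_iu_i^*$ and $\sigma=\sum_jb_jv_jv_j^*$ in orthonormal
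eigenbases, and expand $h=\sum_{i,j}h_{ji}v_ju_i^*$. Then
$$G_s(\rho,\sigma;h)=\sum_{i,j}\Big(2(a_i-b_j)\re\big[\overline{h_{ji}}\,\langle v_j,u_i\rangle\big]
-\big(sa_i+(1-s)b_j\big)|h_{ji}|^2\Big).$$
Maximizing over each entry separately gives
$$\sup_hG_s(\rho,\sigma;h)=\sum_{i,j}|\langle v_j,u_i\rangle|^2\,\frac{(a_i-b_j)^2}{sa_i+(1-s)b_j},$$
where terms with $a_i=b_j=0$ are omitted. Taylor's formula for $x\log x$ says that
$$\int_0^1\frac{(1-s)(a-b)^2}{sa+(1-s)b}\,\mathrm{d}s=a\log\frac{a}{b}-a+b,$$
and both sides are infinite when $a>0=b$. Sum this identity with the weights
$|\langle v_j,u_i\rangle|^2$. The logarithmic terms add up to $D(\rho\|\sigma)$, and the
others add up to $\tr\sigma-\tr\rho=0$.
\end{proof}

\begin{lemma}\label{lem:usc}
The maximum in \eqref{eqn:sdp} is attained and lies in $[0,1]$. If $\N_j\to\N$, then
$\limsup_j\kappa(\N_j)\le\kappa(\N)$.
\end{lemma}

\begin{proof}
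The point $Q=Z=0$ is feasible, so we may restrict to feasible points of nonnegative
value. Let $q=\tr Q$ and $z=\|\tr_BZ\|$ at such a point. Taking the trace of each
block gives $(d_Aq)^2\le\tr J\cdot\tr Z\le d_A^2z$, so $q^2\le z\le2q$. It follows
that the value is at most $2q-q^2\le1$, that $\|Z\|\le d_Az\le4d_A$, and that
$\|Q\|^2\le\|J\|\|Z\|\le4d_A^2$. These points therefore lie in a compact set that does
not depend on the channel. The constraint is closed in $(J,Q,Z)$ and the objective is
continuous, so both assertions follow by passing to convergent subsequences.
\end{proof}

\begin{lemma}\label{lem:depol}
The depolarizing channel satisfies \eqref{eqn:depol}.
\end{lemma}

\begin{proof}
Let $y=1-p$ and $\Omega=\sum_i\ket{i}\otimes\ket{i}$. Then $J=(p/d)I+y\,\Omega\Omega^*$, so
$$J^{-1}=\frac{d}{p}\,(I-c\,\Omega\Omega^*)\qquad\text{and}\qquad
M_\lambda=\frac{d}{p}\,(I-c\lambda^\top),\qquad\text{where }c=\frac{dy}{p+d^2y}.$$
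The trace of $M_\lambda^{-1}$ is a symmetric convex function of the eigenvalues of
$\lambda$, so it is smallest at $\lambda=I/d$. By \eqref{eqn:dual},
$$\kappa(\mathcal{D}_p)=\frac{p}{1-c/d}=\frac{p(p+d^2y)}{p+(d^2-1)y}
=1-\frac{(d^2-1)y^2}{1+(d^2-2)y}.$$
The lemma now follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
For a distribution $\lambda$ of full support, let
$f_\lambda(W)=\sum_b\big(\sum_x\lambda_x/W(b|x)\big)^{-1}$, and let $f=\inf_\lambda f_\lambda$.
If all entries of $W$ are positive, then $J$ is diagonal and invertible, and
\eqref{eqn:dual} gives $\kappa(W)=f(W)$.

Each $f_\lambda$ is continuous, nondecreasing, and homogeneous of degree one on
nonnegative matrices. Hence $f(\mathcal{D}_\eps\circ W)\ge(1-\eps)f(W)$ and
$\limsup_{\eps\to0}f(\mathcal{D}_\eps\circ W)\le f(W)$. By \eqref{eqn:limit},
$\kappa(W)=f(W)$ for all $W$.

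Finally, a harmonic mean is at least the smallest of its arguments, and with positive weights it
vanishes if any argument does. So $f(W)=0$ exactly when $\min_xW(b|x)=0$ for every $b$.
\end{proof}

\end{document}
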